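\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{lm}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{rmk}[dfn]{Remark}
\newtheorem{para}[dfn]{}
\newtheorem*{thmmain}{Theorem \ref{main}}
\newtheorem*{thmupper}{Theorem \ref{upper}}
\newtheorem*{thmcurrent}{Theorem \ref{current}}
\newtheorem*{cordim}{Corollary \ref{dimension}}
\numberwithin{equation}{dfn}

\newcommand{\fu}{\mathfrak{u}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\wt}{\widetilde}
\newcommand{\cl}{\mathcal}

\begin{document}

\title[Ado's theorem for central extensions]{The exact exponent in Ado's theorem for central extensions in characteristic zero}
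\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H\subset \GL_d$ be a linear algebraic group over a field of characteristic zero, and let $\wt H$ be a central extension of $H$ by the additive group. We attach to the extension its \textit{weight}, a filtered version of the nilpotency class. We prove that if the weight is at most $c$, with $c\ge2$, then $\wt H$ has a faithful representation of dimension at most $5d^{2\lfloor (c+1)/3\rfloor}$, and that this exponent is optimal for every $c$. For central extensions of matrix groups over a nilpotent algebra we compute the exponent of each individual extension: it is twice the order of nilpotence of Connes' periodicity operator on the defining cocycle. We also replace the exponent $c$ in Birkhoff's bound for unipotent groups of class $c$ by $2c/5+O(1)$.
\end{abstract}

\maketitle

\section*{Introduction}

This paper measures how much a faithful representation has to grow when a group is replaced by a central extension. Let $k$ be a field of characteristic zero, and write $\mu(G)$ for the least dimension of a faithful representation of a linear algebraic group $G$ over $k$. Suppose we are given a faithful representation of $H$ of dimension $d$ and a central extension
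$$1\to\Ga\to\wt H\to H\to 1\,.$$
We ask for the size of $\mu(\wt H)$ as a function of $d$. This is the essential step in Ado's theorem, since the adjoint representation takes care of everything but the center. It is also converse to a question studied by Dan-Cohen in his work on moduli of unipotent representations \cite{DC}. There, two representations with a common subquotient give rise to a class in $H^2(H,k)$, the obstruction to gluing them. Here the class is given, and we look for small representations which it obstructs.

Quantitative forms of Ado's theorem go back to Birkhoff \cite{Bi}, who showed that a nilpotent Lie algebra of dimension $n$ and class $c$ has a faithful representation of dimension at most $1+n+\dots+n^c$. This was refined by de Graaf \cite{dG}, Burde \cite{Bu} and Moens \cite{Mo}, all of whom work with quotients of the enveloping algebra. If the Lie algebra is positively graded, its Euler derivation provides a faithful representation of dimension $n+1$ (compare \cite{Sc}). Benoist \cite{Be} and Burde and Grunewald \cite{BG} showed that dimension $n+1$ does not suffice in general. The lower bounds in those papers, and in \cite{CR}, are at most linear in $n$.

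We determine the order of magnitude of $\mu(\wt H)$ in terms of $d$ and of an invariant of the extension which we call its \textit{weight}. The given representation induces a filtration on the Lie algebra of the unipotent radical of $H$. The weight is at most $c$ if lifts of elements of filtration $a$ and $b$ commute whenever $a+b>c$. When the filtration is the descending central series, this says that the unipotent radical of $\wt H$ has class at most $c$. Let $\mu_c(d)$ be the largest value of $\mu(\wt H)$ for $H\subset\GL_d$ and $\wt H$ of weight at most $c$.

\begin{thmmain}
For every $c\ge2$ there is an $\varepsilon_c>0$ such that, for all $d\ge1$,
$$\varepsilon_c\, d^{\,2\lfloor (c+1)/3\rfloor}\ \le\ \mu_c(d)\ \le\ 5\,d^{\,2\lfloor (c+1)/3\rfloor}\,.$$
\end{thmmain}

The paper is arranged as follows. Section \ref{Weight} defines the weight and reduces the construction of representations to finding a primitive of an invariant two-form with coefficients in a small module. In section \ref{Euler} we find such primitives.

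\begin{thmupper}
Suppose $\wt H$ has weight at most $c$, and let $U$ be the unipotent radical of $H$. Then for $0\le s\le c$,
$$\mu(\wt H)\le d+1+d^{2s}+2(1+\dim U)^{\lfloor (c-s)/2\rfloor}\,.$$
\end{thmupper}

\noindent In the absence of a grading there is no Euler derivation. But the given representation supplies a vector field on $U$ which agrees with an Euler field to leading order and whose coefficients lie in a module of dimension at most $d^2$. Each use of it removes one layer of the cocycle. What remains after $s$ uses is integrated by brute force.

Section \ref{Current} treats the central extension $\wt U_N$ of $1+M_N(R)$ defined by a cyclic one-cocycle $\omega$ on a finite dimensional nilpotent algebra $R$. Here the answer is given by Connes' operator $S$.

\begin{thmcurrent}
Suppose $[\omega]\ne0$, and let $\nu$ be the least integer with $S^\nu[\omega]=0$. Let $L\subset\GL_N$ be a reductive subgroup containing all matrices $\operatorname{diag}(t,t^3,\dots,t^{3^{N-1}})$. Then
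$$\binom N{2\nu}\ \le\ \mu(L\ltimes\wt U_N)\ \le\ 3\big(N(1+\dim R)\big)^{2\nu}\,.$$
\end{thmcurrent}

\noindent For the lower bound we evaluate a matrix coefficient on products of root vectors arranged around a cycle. Reordering these products generates the cyclic bicomplex. Unless the representation has many different torus characters, we obtain a cochain which bounds $S^{\nu-1}\omega$.

In section \ref{Maximal} we construct, for each $j$, a cocycle of weight $3j+2$ which is not killed by $S^j$. It comes from a formal noncommutative torus. Burghelea's theorem gives the nonvanishing on the torus, and an excision lemma moves it into a nilpotent subquotient with no loss of weight. Section \ref{Exponent} assembles the main theorem and the following bounds in terms of the dimension of the group.

\begin{cordim}
Fix $c\ge2$. If $G=T\ltimes U$ has dimension $n$, with $T$ a split torus (possibly trivial) and $U$ unipotent of class at most $c$, then $\mu(G)\le 7n^{2\lceil (c-1)/5\rceil+1}$. There are such groups of arbitrarily large dimension with $\mu(G)\ge\varepsilon'_c\,n^{\lfloor(c+1)/3\rfloor}$, where $\varepsilon_c'>0$ depends only on $c$.
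\end{cordim}

Two questions are not settled here. First, I have not closed the gap between $c/3$ and $2c/5$ in Corollary \ref{dimension}: the exponent is exact in terms of $d$, but not in terms of $n$. Second, our upper bounds apply in particular to unipotent groups, but the extremal groups have the form $\Gm\ltimes U$. For $U$ itself we prove the lower bound only for representations whose isomorphism class is fixed by a certain automorphism. This is the kind of condition imposed by Frobenius in the $p$-adic applications envisaged in \cite{DC}. I do not know whether the exponent drops when it is removed.

\subsection*{Notations and conventions}

\begin{para}
Groups are linear algebraic groups over $k$, and their representations are algebraic and finite dimensional. Every group has a Levi decomposition $L\ltimes U$, with $U$ unipotent and $L$ reductive (not necessarily connected). A representation of $L\ltimes U$ amounts to a representation of $L$ with an $L$-equivariant nilpotent action of $\fu=\operatorname{Lie}U$.
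\end{para}

\begin{para}\label{ext}
A \textit{central extension} of $H=L\ltimes U$ always means one by $\Ga$. It has the form $\wt H=L\ltimes\wt U$. We may write $\wt\fu=\fu\oplus kz$ as an $L$-module, and then the bracket of $x,y\in\fu$ in $\wt\fu$ is $[x,y]+\omega(x,y)z$ for an $L$-invariant two-cocycle $\omega$. Every such cocycle arises in this way. We identify elements of $\fu$ with left invariant vector fields on $U$, and $\omega$ with a closed left invariant two-form.
\end{para}

\begin{para}\label{cyclic}
Algebras are associative and need not have a unit; $R^+$ denotes $k\oplus R$. Our reference for cyclic homology is \cite{Lo}. For $m<n$ the face $d_m$ of $a_0\otimes\dots\otimes a_n$ multiplies $a_m$ and $a_{m+1}$, and $d_n$ gives $a_na_0\otimes a_1\otimes\dots\otimes a_{n-1}$. On multilinear forms we have the operators
$$b=\sum_{m=0}^n(-1)^md_m^*\,,\qquad b'=\sum_{m=0}^{n-1}(-1)^md_m^*\,,\qquad \Sigma=\sum_{m=0}^n\lambda^m\,,$$
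where $(\lambda\phi)(a_0,\dots,a_n)=(-1)^n\phi(a_n,a_0,\dots,a_{n-1})$. The cyclic bicomplex has vertical differentials $b$ and $-b'$ in its even and odd columns, and horizontal differentials $1-\lambda$ and $\Sigma$ leaving them. Its cohomology is $HC^*(R)$, and $S$ is the shift by two columns. A \textit{cyclic one-cocycle} is an antisymmetric bilinear form $\omega$ with $b\omega=0$.

Cyclic homology is defined for any sequence of vector spaces with faces and cyclic operators, and is computed by Connes' complex $C^\lambda$ of coinvariants. The space $HC^n$ is dual to $HC_n$. On cycles of $C^\lambda$, the operator $S$ is given by a universal linear combination of the $d_id_j$ \cite[\S\S2.1, 2.2]{Lo}.
\end{para}

\section{Weight and primitives}\label{Weight}

\begin{dfn}
A \textbf{filtered linear group of degree} $d$ is a closed subgroup $H=L\ltimes U$ of $\GL(V)$, where $\dim V=d$, together with a finite decreasing filtration $V=V^0\supset V^1\supset\cdots$ by subrepresentations, ending in zero, such that $U$ acts trivially on each $V^m/V^{m+1}$. For $i\ge1$ we put
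$$\End^i=\{x\in\End V\mid xV^m\subset V^{m+i}\text{ for all }m\}\,,\qquad \fu_i=\fu\cap\End^i.$$
\end{dfn}

\begin{dfn}
Let $\wt H$ be a central extension of a filtered linear group, and let $\wt\fu_i$ be the preimage of $\fu_i$. The extension has \textbf{weight at most} $c$ if $[\wt\fu_a,\wt\fu_b]=0$ whenever $a+b>c$. We write $\mu_c(d)$ for the supremum of $\mu(\wt H)$ over all such extensions of filtered linear groups of degree $d$.
\end{dfn}

\begin{rmk}\label{class}
Any $H\subset\GL(V)$ is filtered by $V^m=\fu^mV$, and any central extension has finite weight. If the weight is at most $c$, then $\wt U$ has class at most $c$. The converse holds when $(\fu_i)$ is the descending central series.
\end{rmk}

\begin{lm}\label{primitive}
In the notation of \ref{ext}, let $\theta$ be an $L$-invariant one-form on $U$ with $d\theta=\omega$. Let $M\subset\cl O(U)$ be a finite dimensional subspace, stable under $\fu$ and under conjugation by $L$, which contains the constants and the functions $\theta(x)$, $x\in\fu$. Then
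$$\mu(\wt H)\le\mu(H)+\dim M+1\,.$$
\end{lm}

\begin{proof}
The equation $d\theta=\omega$ reads
$$x\theta(y)-y\theta(x)=\theta([x,y])+\omega(x,y)\,.$$
So the action of $\fu$ on $M$ extends to an action of $\wt\fu$ on $M\oplus kv_0$, with $(x+tz)v_0=\theta(x)+t$. This action is nilpotent, and it is $L$-equivariant if $L$ fixes $v_0$. Since $z$ acts nontrivially, the sum of this representation and a faithful representation of $H$ is faithful for $\wt H$.
\end{proof}

\begin{rmk}
The representation just constructed is glued from the two representations $M$ and $(M\oplus kv_0)/k$ of $H$ along $M/k$. Up to sign, $\omega$ is the obstruction to gluing them over $H$ itself. For flag representations this is the obstruction considered in \cite{DC}.
\end{rmk}

\section{An approximate Euler field}\label{Euler}

\begin{thm}\label{upper}
Let $H=L\ltimes U$ be a filtered linear group of degree $d$, and let $\wt H$ be a central extension of weight at most $c$. Then for $0\le s\le c$,
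$$\mu(\wt H)\le d+1+d^{2s}+2(1+\dim U)^{\lfloor (c-s)/2\rfloor}\,.$$
\end{thm}

The proof occupies paragraphs \ref{height}--\ref{count}. All choices are made $L$-equivariantly, which is possible because $L$ is reductive.

\begin{para}\label{height}
Choose splittings $V=\bigoplus V(m)$ and $\fu=\bigoplus\fu(i)$ of the filtrations. Write a point of $U$ as $g=\exp X$, with $X=\sum X_i$ and $X_i\in\fu(i)$. We grade the forms on $U$ by \textit{height}: a linear coordinate on $\fu(i)$ has height $i$, and so does its differential. Let $\cl R$ be the vector field $\dot X=\sum iX_i$. The Lie derivative $\cl L_{\cl R}$ is multiplication by $h$ on forms homogeneous of height $h$.

Say that a function or form on $U$ with values in $\End^1$ has \textit{excess} $r\ge0$ if, for every $h$ with $h+r\ge1$, its component of height $h$ takes values in $\End^{h+r}$. Thus $X$ and $dX$ have excess $0$, and a constant $x\in\fu$ has excess $1$. The operator
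$$J=\frac{1-e^{-\ad X}}{\ad X}$$
and its inverse preserve excess, and $g^{-1}dg=J\,dX$. In particular $g^{-1}dg$ has excess $0$. Since $\omega(\fu_a,\fu_b)=0$ for $a+b>c$, the form $\omega$ has height at most $c$.

For a function $y:U\to\fu$, let $\cl V_y$ be the vector field on which $g^{-1}dg$ takes the value $y$. It is given by $\dot X=J^{-1}y$. So if $y$ has excess $r$, then contraction with $\cl V_y$ and Lie derivative along $\cl V_y$ lower the height by at least $r$.
\end{para}

\begin{para}\label{field}
Let $\Delta\in\End V$ act as $m$ on $V(m)$, and put
$$a(g)=g^{-1}\Delta g-\Delta=J[\Delta,X]\ \in\End^1.$$
Since $\fu_i=\fu\cap\End^i$, there is a projection $\pi:\End^1\to\fu$ with $\pi(\End^i)=\fu_i$ for all $i$. Define
$$\cl B=\cl V_{\pi a}\,.$$
The function $[\Delta,X]-\sum iX_i$ has excess $1$. Hence so does
$$\pi J\Big([\Delta,X]-\sum iX_i\Big)=\pi a-J\sum iX_i\,,$$
and the vector field attached to this function is $\cl B-\cl R$. Therefore
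\begin{equation}\label{lowers}
\cl L_{\cl B}-h\ \text{ maps forms of height $\le h$ to forms of height $\le h-1$.}
\end{equation}
\end{para}

\begin{para}\label{peel}
Let $P_s\subset\cl O(U)$ consist of the polynomials of degree at most $s$ in the coordinates of $a(g)$. As $\dim\End^1<d^2$, we have $\dim P_s\le d^{2s}$. The identity $a(gh)=h^{-1}a(g)h+a(h)$ shows that $P_s$ is stable under $\fu$, and it is clearly stable under $L$. Let $\Omega_s$ be the space of linear combinations of left invariant forms with coefficients in $P_s$. Then
$$d\Omega_s\subset\Omega_s\,,\qquad \iota_{\cl B}\Omega_s\subset\Omega_{s+1}\,,\qquad \cl L_{\cl B}\Omega_s\subset\Omega_{s+1}\,.$$
Put
$$\eta=\prod_{i=0}^{s-1}\Big(1-\frac{\cl L_{\cl B}}{c-i}\Big)\,\omega\,.$$
This form is closed, and by \eqref{lowers} it has height at most $c-s$. Moreover $\omega-\eta=\cl L_{\cl B}\,q(\cl L_{\cl B})\,\omega$ for a polynomial $q$ of degree less than $s$. By Cartan's formula,
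$$\omega-\eta=d\alpha\,,\qquad\text{where}\quad\alpha=\iota_{\cl B}\,q(\cl L_{\cl B})\,\omega\in\Omega_s\,.$$
\end{para}

\begin{para}\label{count}
Write $\eta=\sum\eta_h$ as a sum of homogeneous forms, and put $\beta=\sum h^{-1}\iota_{\cl R}\eta_h$. Then $d\beta=\eta$, and $\beta$ has height at most $c-s$. Let $M'$ be the span of the functions
$$x_1\cdots x_{r-1}\,\beta(x_r)\,,\qquad r\ge1,\quad x_1,\dots,x_r\in\fu\,.$$
It is stable under $\fu$ and $L$. Put $n=\dim U$ and $t=\lfloor(c-s)/2\rfloor$. The functions with $r\le t$ span a space of dimension at most $(n+1)^t$. By \ref{height}, those with $r>t$ have height at most $c-s-t-1\le t$. They are thus polynomials of degree at most $t$ in $n$ variables, and also span a space of dimension at most $(n+1)^t$. Lemma \ref{primitive}, applied to $\theta=\alpha+\beta$ and $M=P_s+M'$, now gives the theorem. \qed
\end{para}

\begin{cor}\label{five}
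For $c\ge2$ we have $\mu_c(d)\le5d^{2\lfloor(c+1)/3\rfloor}$.
\end{cor}

\begin{proof}
Take $s=\lfloor(c+1)/3\rfloor\ge1$. Then $c\le3s+1$, so $\lfloor(c-s)/2\rfloor\le s$. Also $1+\dim U\le d^2$.
\end{proof}

\begin{cor}\label{twofifths}
Let $G=T\ltimes U$ have dimension $n$, where $T$ is a split torus and $U$ is unipotent of class at most $c$, with $c\ge2$. Then $\mu(G)\le7n^{2s+1}$, where $s=\lceil(c-1)/5\rceil$.
\end{cor}

\begin{proof}
Consider the $T$-stable filtrations $\fu=F_1\supset\dots\supset F_{c+1}=0$ with $[F_a,F_b]\subset F_{a+b}$. The descending central series is one. Choose one for which $\sum\dim F_i$ is maximal. We claim that if $i<c$, $x\in F_i$, and $[x,F_b]\subset F_{i+b+1}$ for all $b$, then $x\in F_{i+1}$. Otherwise there is such an $x\notin F_{i+1}$ which is an eigenvector for $T$, and replacing $F_{i+1}$ by $F_{i+1}+kx$ gives a larger filtration of the same kind.

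Let $V_T$ be a faithful representation of $T$ of dimension $\dim T$. Put $V=V_T\oplus\fu$, with $V^i=F_i$ for $i\ge1$. By the claim, $H=G/\exp F_c$ acts faithfully on $V$, and the induced filtration on $\fu/F_c$ is the image of $F$. So for each nonzero $T$-invariant linear form $\varphi$ on $F_c$, the group $G/\exp(\ker\varphi)$ is a central extension, of weight at most $c$, of a filtered linear group of degree $n$. Since $c\le5s+1$, Theorem \ref{upper} gives it a faithful representation of dimension at most $5n^{2s}$.

Take the sum of these representations over a basis of invariant forms, and add $V$ and the adjoint representation of $G$. An element of the kernel has the form $\exp x$ with $x\in F_c$. Because it acts trivially on $\operatorname{Lie}T$, the vector $x$ is $T$-invariant. Because every $\varphi$ vanishes on it, $x=0$.
\end{proof}

\section{Current groups}\label{Current}

In this section $R$ is a finite dimensional nilpotent algebra and $\omega$ is a cyclic one-cocycle on $R$.

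\begin{para}
Let $U_N$ be the unipotent group $1+M_N(R)$. The form
$$\omega_N(x,y)=\sum_{i,l}\omega(x_{il},y_{li})$$
is a $\GL_N$-invariant two-cocycle on its Lie algebra $M_N(R)$ (see \cite{KL}), and we denote the resulting central extension by $\wt U_N$. In its Lie algebra,
$$[E_{ij}(a),E_{lm}(a')]=\delta_{jl}E_{im}(aa')-\delta_{mi}E_{lj}(a'a)+\delta_{jl}\delta_{mi}\,\omega(a,a')z\,.$$
Let $\chi:\Gm\to\GL_N$ be given by $\chi(t)=\operatorname{diag}(t,t^3,\dots,t^{3^{N-1}})$, and let $\Fr$ be the automorphism of $\wt U_N$ induced by $\chi(2)$.
\end{para}

\begin{thm}\label{current}
Suppose $[\omega]\ne0$ in $HC^1(R)$. There is a least integer $\nu$ with $S^\nu[\omega]=0$. For every reductive subgroup $L\subset\GL_N$ containing the image of $\chi$,
$$\binom N{2\nu}\ \le\ \mu(L\ltimes\wt U_N)\ \le\ 3\big(N(1+\dim R)\big)^{2\nu}\,.$$
\end{thm}

We treat the lower bound first, in a stronger form. It may be compared with the fact that the center of an affine Kac--Moody algebra is invisible in small quotients of its enveloping algebra; see \cite{Bil,BS} for two versions of that statement.

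\begin{prop}\label{lower}
Suppose $S^j[\omega]\ne0$. Let $W$ be a representation of $\wt U_N$ on which $z$ acts nontrivially and which is isomorphic to its pullback by $\Fr$. Then $\dim W\ge\binom N{2j+2}$.
\end{prop}

We prove this in paragraphs \ref{words}--\ref{characters}.

\begin{para}\label{words}
We may assume that $k$ is algebraically closed. Let $\Phi$ be an automorphism of $W$ with $\Phi x\Phi^{-1}=\Fr(x)$ for all $x$ in the Lie algebra. Choose a generalized eigenvector $w$ of $\Phi$ with $zw\ne0$, and a linear form $\varphi$ on $W$ with $\varphi(zw)=1$.

Fix a set $I\subset\{1,\dots,N\}$ with $2j+2$ elements, and let $n\le2j+1$. Given $a_0,\dots,a_n\in R$ and distinct $i_0,\dots,i_n\in I$, put
$$x_m=E_{i_mi_{m+1}}(a_m)\,,\qquad m\in\mathbb Z/(n+1)\,.$$
Two of these elements commute unless they are neighbors in the cyclic order. If $n\ge2$, then $[x_m,x_{m+1}]=E_{i_mi_{m+2}}(a_ma_{m+1})$.

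Let $\epsilon=(\epsilon_0,\dots,\epsilon_n)$ be a nonconstant sequence of signs. We can multiply $x_0,\dots,x_n$ in an order in which $x_m$ stands to the left of $x_{m+1}$ exactly when $\epsilon_m=+$. The product $x_\epsilon\in\End W$ depends only on $\epsilon$, since two such orders differ by interchanges of commuting factors. Define a multilinear form $[\epsilon]$ by letting $[\epsilon](a_0,\dots,a_n)$ be the average of $\varphi(x_\epsilon w)$ over all choices of $i_0,\dots,i_n$. Then
\begin{equation}\label{rotate}
[\epsilon_0,\dots,\epsilon_n](a_n,a_0,\dots,a_{n-1})=[\epsilon_1,\dots,\epsilon_n,\epsilon_0](a_0,\dots,a_n)\,.
\end{equation}
Suppose that $\epsilon^+$ and $\epsilon^-$ are obtained by inserting $+$ and $-$ in position $m$ of a nonconstant sequence $\epsilon'$. Then
\begin{equation}\label{flip}
[\epsilon^+]-[\epsilon^-]=d_m^*[\epsilon']\,.
\end{equation}
Indeed, take a product which computes the right side, and expand its factor $[x_m,x_{m+1}]$.
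\end{para}

\begin{para}\label{relations}
For $n\ge1$ let $u_n=[+,-,+,\dots]$ and $v_n=[-,+,-,\dots]$ be the forms in $n+1$ variables attached to the two alternating sequences. Let $u_0(a)$ be the average of $\varphi(E_{ii}(a)w)$ over $i\in I$. The commutator $[x_0,x_1]$ for $n=1$ gives
\begin{equation}\label{rel1}
u_1-v_1=bu_0+\omega\,.
\end{equation}
Now let $n\ge2$, and pass from $(+,-,\dots)$ to $(-,+,\dots)$ by changing the signs one at a time from left to right. When the sign in position $m$ is changed, it is equal to $(-1)^m$, and the remaining signs form the sequence $(-,+,\dots)$. If we proceed from right to left instead, they form the sequence $(+,-,\dots)$. So \eqref{flip} gives
\begin{equation}\label{rel2}
u_n-v_n=bv_{n-1}=bu_{n-1}\qquad(n\ge2)\,.
\end{equation}

Let $r\ge1$. By \eqref{rotate}, $\lambda u_{2r-1}=-v_{2r-1}$ and $\lambda v_{2r-1}=-u_{2r-1}$. Also by \eqref{rotate}, the sequence which defines $\lambda u_{2r}$ is that of $v_{2r}$ with its last sign changed from $-$ to $+$. Thus $\lambda u_{2r}=v_{2r}+d_{2r}^*v_{2r-1}$. Together with \eqref{rel2}, these identities yield
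\begin{equation}\label{rel3}
\Sigma v_{2r-1}=-r(u_{2r-1}-v_{2r-1})\,,\qquad(1-\lambda)u_{2r}=b'v_{2r-1}\,.
\end{equation}
\end{para}

\begin{para}\label{bounding}
Form a cochain of total degree $2j$ in the cyclic bicomplex as follows. For $0\le r\le j$, place $u_{2r}/r!$ in column $2j-2r$. For $1\le r\le j$, place $v_{2r-1}/r!$ in column $2j-2r+1$. By \eqref{rel3}, its coboundary vanishes in the odd columns, and its component in column $2j-2r+2$, for $1\le r\le j$, is
$$\frac{bu_{2r-2}-(u_{2r-1}-v_{2r-1})}{(r-1)!}\,.$$
The component in column $0$ is $bu_{2j}/j!$. By \eqref{rel1} and \eqref{rel2}, the coboundary is therefore the sum of $(u_{2j+1}-v_{2j+1})/j!$ in column $0$ and $-\omega$ in column $2j$. Since $S^j[\omega]\ne0$, one of the forms $u_{2j+1}$, $v_{2j+1}$ is nonzero.
\end{para}

\begin{para}\label{characters}
These two forms are computed by multiplying $x_0x_2\cdots x_{2j}$ and $x_1x_3\cdots x_{2j+1}$ in the two possible orders. So for some choice of the $a_m$ and $i_m$, one of these two operators does not annihilate $w$. In either of them every element of $I$ occurs exactly once as an index. Hence, if $w$ belongs to the eigenvalue $\zeta$ of $\Phi$, then $\Phi$ also has an eigenvalue $2^\kappa\zeta$ with
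$$\kappa=\sum_{i\in I}\pm3^{i-1}.$$
By uniqueness of balanced ternary expansions, $\kappa$ determines $I$. So $\Phi$ has at least $\binom N{2j+2}$ eigenvalues, which proves the proposition. \qed
\end{para}

\begin{para}\label{hopf}
For the upper bound we use Quillen's description of odd cyclic homology (\cite{Qu}; see also \cite{CQ}). Let $\cl T$ be the free algebra without unit on the vector space $R$, and let $\cl I$ be the kernel of $\cl T\to R$, $x\mapsto\bar x$. Then
$$HC_{2m+1}(R)\cong(\cl I^{m+1}\cap[\cl T,\cl T])/[\cl I,\cl I^m]\,,$$
where $\cl I^0=\cl T^+$. Up to a nonzero scalar, $S$ is induced by the inclusions of the powers of $\cl I$. For $m=0$, the element $\sum[x_i,y_i]$ corresponds to the cycle $\sum\bar x_i\otimes\bar y_i$.

Since $HC^1(\cl T)=0$, there is a linear form $\tau$ on $[\cl T,\cl T]$ with
\begin{equation}\label{tau}
\tau([x,y])=\omega(\bar x,\bar y)\,.
\end{equation}
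If $S^\nu[\omega]=0$, then $\tau$ vanishes on $\cl I^{\nu+1}\cap[\cl T,\cl T]$. So it extends to a linear form on $\cl T/\cl I^{\nu+1}$.
\end{para}

\begin{para}
\textit{Proof of Theorem \ref{current}.} The group $L\ltimes U_N$ acts faithfully on $(R^+)^N$. If we filter this space by the powers of $R$, the weight of $L\ltimes\wt U_N$ is bounded independently of $N$. Every representation of $L\ltimes\wt U_N$ is isomorphic to its pullback by $\Fr$. So Corollary \ref{five} and Proposition \ref{lower} show that $\nu$ exists (this also follows from \cite{Go}), and Proposition \ref{lower} with $j=\nu-1$ gives the lower bound.

Take $\tau$ as in \ref{hopf}. Let $\sigma:R^+\to\cl T^+/\cl I^{\nu+1}$ be the tautological linear section, and apply it to matrices entry by entry. For $g\in U_N$, the matrix $\varpi=1-\sigma(g^{-1})\sigma(g)$ has entries in $\cl I/\cl I^{\nu+1}$. Hence $\sigma(g)$ is invertible, with inverse $\sum_{i=0}^\nu\varpi^i\sigma(g^{-1})$. Put
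$$\vartheta=\sigma(g)^{-1}d\sigma(g)\,,\qquad\theta=-\tau(\tr\vartheta)\,.$$
For $x\in M_N(R)$ the matrix $\vartheta(x)$ reduces to $x$ modulo $\cl I$. By the Maurer--Cartan equation and \eqref{tau},
$$d\theta(x,y)=\tau\big(\tr[\vartheta(x),\vartheta(y)]\big)=\omega_N(x,y)\,.$$
Since $\sigma(g^{-1})\sigma(gx)\equiv\sigma(x)$ modulo $\cl I$, we have
$$\vartheta(x)=\sum_{i<\nu}\varpi^i\,\sigma(g^{-1})\sigma(gx)+\varpi^\nu\sigma(x)\,.$$

Define $\mathbf a(g)\in M_N(R^+\otimes R^+)$ by $\mathbf a(g)_{im}=\sum_l(g^{-1})_{il}\otimes g_{lm}$. The constant $1$, and the coordinates of $\varpi$ and of $\sigma(g^{-1})\sigma(gx)$, are linear functions of $\mathbf a(g)$. So $\theta(x)$ lies in the space $M$ spanned by products of $\nu$ coordinates of $\mathbf a(g)$. This space is stable under $\GL_N$, and under right translation because $\mathbf a(gh)=h^{-1}\mathbf a(g)h$. Its dimension is at most $(N\dim R^+)^{2\nu}$. As $\theta$ is $\GL_N$-invariant, Lemma \ref{primitive} gives the upper bound. \qed
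\end{para}

\section{Cocycles of maximal order}\label{Maximal}

Throughout this section we fix $j\ge0$ and put $c=3j+2$ and $p=2j+2$.

\begin{thm}\label{example}
There are a finite dimensional algebra $R$, a filtration
$$R=R_1\supset R_2\supset\dots\supset R_{c+1}=0\,,\qquad R_aR_b\subset R_{a+b}\,,$$
and a cyclic one-cocycle $\omega$ on $R$, such that $\omega(R_a,R_b)=0$ for $a+b>c$ and $S^j[\omega]\ne0$.
\end{thm}

The construction is given in \ref{torus}--\ref{descend}. It relies on the following excision lemma, in which a subscript $w$ denotes the part of total degree $w$ in $\hbar$.

\begin{lm}\label{excision}
Let $D$ be an algebra with unit and let $w\ge1$. The complex
$$C^\lambda(D[\hbar])_w\,/\,C^\lambda(\hbar D[\hbar])_w$$
has no homology in degrees less than $w$.
\end{lm}

\begin{proof}
Picture $a_0\hbar^{m_0}\otimes\dots\otimes a_n\hbar^{m_n}$ as a circle carrying $w$ beads, divided by $n+1$ cuts into arcs labeled $a_0,\dots,a_n$. The subcomplex is spanned by the configurations in which every arc contains a bead. Let $K\supset K'$ be the analogous pair of complexes of configurations with one marked bead, which we place on the arc labeled $a_0$. Summing over all markings and forgetting the marking are chain maps of pairs, and their composite is multiplication by $w$. So it suffices to prove the assertion for $K/K'$.

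Starting from the marked bead, number the gaps between consecutive beads $1,\dots,w$, and let $k_g$ be the number of cuts in gap $g$. Then $K$ is the sum, over all nonzero $(k_1,\dots,k_w)$, of $D^{\otimes\sum k_g}$ placed in degree $\sum k_g-1$. The differential erases one cut at a time, with alternating signs, and multiplies the adjacent labels. Let $K^{(r)}$ be the subcomplex in which $k_g\le1$ for all $g>r$. Then $K^{(0)}=K'$ and $K^{(w)}=K$, and in $K^{(r)}/K^{(r-1)}$ we have $k_r\ge2$.

Suppose $r\ge2$, and filter $K^{(r)}/K^{(r-1)}$ by the number of cuts outside the first gap. Each graded piece is a sum of shifted copies of the bar complex $(D^{\otimes(k_1+1)},b')_{k_1\ge0}$. This is acyclic because $D$ has a unit.

Suppose $r=1$, and filter by $k_1$. Up to a shift, each graded piece is the tensor product of $D^{\otimes(k_1-1)}$ with the $(w-1)$-st tensor power over $D$ of the complex of bimodules $D\otimes D\to D$. As a map of left modules, $D\otimes D\to D$ is split surjective with projective kernel. So the homology lies in the terms with $k_2=\dots=k_w=1$. These have degree $k_1+w-2\ge w$.
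\end{proof}

\begin{para}\label{torus}
Let $\Lambda=\mathbb Z^{2j+1}$, with coordinates $x_0,\dots,x_{2j}$, and let $\beta(x,y)=\sum_{i=1}^jx_iy_{j+i}$. Consider the formal noncommutative torus (compare \cite{Co})
$$B=\bigoplus_{x\in\Lambda}k[[\hbar]]\,t_x\,,\qquad t_xt_y=e^{\beta(x,y)\hbar}\,t_{x+y}\,.$$
We regard $B$ as an algebra over $k$, and all tensor products are taken over $k$. Let $\partial$ be the $k[[\hbar]]$-linear derivation $t_x\mapsto x_0t_x$. Let $\tau_c(a)$ be the coefficient of $\hbar^ct_0$ in $a$. Then $\tau_c$ is a trace and $\tau_c\partial=0$, so
$$\omega(a,a')=\tau_c(a\,\partial a')$$
is a cyclic one-cocycle. It vanishes on $\hbar^aB\times\hbar^bB$ if $a+b>c$. The substitution $\hbar\mapsto4\hbar$, $t_x\mapsto t_{2x}$ defines an endomorphism $\psi$ of $B$, and
\begin{equation}\label{eigen}
\psi^*\omega=2^{2c+1}\omega=2^{6j+5}\omega\,.
\end{equation}

Filter $B^{\otimes(n+1)}$ by the subspaces $F^w$ of tensors of total order at least $w$ in $\hbar$. Let $\cl C_n$ be the part of $B^{\otimes(n+1)}/F^{pc+1}$ of total degree $0\in\Lambda$. Let $\cl A_n\subset\cl C_n$ be the subspace spanned by tensors with all entries in $\hbar B$. The faces, the cyclic operators and $\psi$ act on $\cl C$ and $\cl A$. Define the linear form
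$$\Omega=\omega\circ S^j:HC_{2j+1}(\cl C)\to k\,.$$
\end{para}

\begin{para}\label{nonzero}
We claim that $\Omega\ne0$. Put $q=e^\hbar$. The elements $q^mt_x$, for $m\in\mathbb Z$ and $x\in\Lambda$, form a group $\Gamma$. It is the central extension of $\Lambda$ by $\langle q\rangle\cong\mathbb Z$ whose class is
$$[\beta]=\sum_{i=1}^jx_i\wedge x_{j+i}\in H^2(\Lambda,k)\,.$$
Let $C(k\Gamma)_q$ be spanned by the tensors $g_0\otimes\dots\otimes g_n$ with $g_0\cdots g_n=q$. It maps to $\cl C$.

Burghelea's theorem \cite{Bur}, for a central element $q$ of infinite order, identifies the Hochschild and cyclic homology of $C(k\Gamma)_q$ with $H_*(\Gamma,k)$ and $H_*(\Gamma/\langle q\rangle,k)$. It identifies Connes' exact sequence with the Gysin sequence. So $S$ is, up to sign, the cap product with $[\beta]$. The class of $g=q^mt_x$ in $H_1(\Gamma,k)$ corresponds to the cycle $qg^{-1}\otimes g$, on which $\omega$ takes the value $x_0/c!$. Hence the pullback of $\Omega$ to $H_{2j+1}(\Lambda,k)$ is $\pm\, x_0\wedge[\beta]^j/c!$, which is nonzero.
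\end{para}

\begin{para}\label{low}
Next we show that $\Omega$ is nonzero on the image of $HC_{2j+1}(F^p\cl C)$. The associated graded algebra of $B$ is the smooth commutative algebra $D[\hbar]$, where $D=k[\Lambda]$. There is a natural decomposition \cite[Theorem 3.4.12]{Lo}
$$HC_n(D[\hbar])=\Omega^n_{D[\hbar]}/d\Omega^{n-1}_{D[\hbar]}\oplus H_{\mathrm{dR}}^{n-2}\oplus H_{\mathrm{dR}}^{n-4}\oplus\cdots.$$
Consider the forms of degree $0\in\Lambda$ and of degree $w$ in $\hbar$. They are spanned by products of $\hbar^w$ or $d(\hbar^w)$ with $i\le2j+1$ forms $d\log t_x$. On such a product $\psi$ acts as $2^{2w+i}$. If $w<p$, then $2w+i\le6j+3$. Therefore $HC_{2j+1}(\cl C/F^p\cl C)$ is annihilated by $Q(\psi)$, where
$$Q(Y)=\prod_{m=0}^{6j+3}(Y-2^m)^p.$$

By \ref{nonzero} there is a class $\gamma_0$ with $\Omega(\gamma_0)\ne0$. Put $\gamma=Q(\psi)\gamma_0$. Then $\gamma$ comes from $HC_{2j+1}(F^p\cl C)$, and by \eqref{eigen},
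$$\Omega(\gamma)=Q(2^{6j+5})\,\Omega(\gamma_0)\ne0\,.$$
\end{para}

\begin{para}\label{descend}
Connes' complex for $F^p\cl C/F^p\cl A$ has a finite filtration whose graded pieces are direct summands of the complexes of Lemma \ref{excision}, with $w\ge p>2j+1$. So it has no homology in degree $2j+1$, and $\gamma$ is represented by a cycle in Connes' complex for $\cl A$.

A tensor with at most $p$ entries and total order greater than $pc$ has an entry divisible by $\hbar^{c+1}$. So our cycle maps to a cycle $\bar\gamma$ in $C^\lambda_{2j+1}(\hbar B/\hbar^{c+1}B)$. The cocycle $\omega$ descends to the algebra $\hbar B/\hbar^{c+1}B$. Since $S$ is computed on cycles by faces (\ref{cyclic}), we have $\omega(S^j\bar\gamma)=\Omega(\gamma)\ne0$.

Let $R$ be the subalgebra generated by the finitely many entries of a representative of $\bar\gamma$. It is nilpotent and finitely generated, hence finite dimensional. Let $R_i$ consist of its elements divisible by $\hbar^i$. Then $\bar\gamma$ is a cycle for $R$ on which $S^j[\omega]$ does not vanish. This proves Theorem \ref{example}. \qed
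\end{para}

\section{The exponent}\label{Exponent}

\begin{thm}\label{main}
For every $c\ge2$ there is an $\varepsilon_c>0$ such that, for all $d\ge1$,
$$\varepsilon_c\, d^{\,2\lfloor (c+1)/3\rfloor}\ \le\ \mu_c(d)\ \le\ 5\,d^{\,2\lfloor (c+1)/3\rfloor}\,.$$
\end{thm}

\begin{proof}
The upper bound is Corollary \ref{five}. For the lower bound, define $j$ by $j+1=\lfloor(c+1)/3\rfloor$, so that $3j+2\le c$. Take $R$ and $\omega$ from Theorem \ref{example}, and put $N=\lfloor d/\dim R^+\rfloor$. By decreasing $\varepsilon_c$ we may assume that $N\ge2j+2$.

Let $H=\chi(\Gm)\ltimes U_N$ act on the sum $V$ of $(R^+)^N$ and a trivial representation, chosen so that $\dim V=d$. Put $V^i=(R_i)^N$ for $i\ge1$. This makes $H$ a filtered linear group of degree $d$, with $\fu_i=M_N(R_i)$. Hence $\wt H=\chi(\Gm)\ltimes\wt U_N$ has weight at most $3j+2$. By Proposition \ref{lower}, $\mu(\wt H)\ge\binom N{2j+2}$, and $R$ depends only on $c$.
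\end{proof}

\begin{cor}\label{dimension}
Fix $c\ge2$. If $G=T\ltimes U$ has dimension $n$, with $T$ a split torus (possibly trivial) and $U$ unipotent of class at most $c$, then $\mu(G)\le 7n^{2\lceil (c-1)/5\rceil+1}$. There are such groups of arbitrarily large dimension with $\mu(G)\ge\varepsilon'_c\,n^{\lfloor(c+1)/3\rfloor}$, where $\varepsilon_c'>0$ depends only on $c$.
\end{cor}

\begin{proof}
The first assertion is Corollary \ref{twofifths}. The groups $\wt H$ of the preceding proof have dimension $N^2\dim R+2$, and their unipotent radicals have class at most $c$ by \ref{class}.
\end{proof}

\begin{rmk}
Comparing Corollary \ref{five} with Proposition \ref{lower} also gives a statement about cyclic cohomology alone. Let $R$ be a finite dimensional algebra with a multiplicative filtration $R=R_1\supset\dots\supset R_{c+1}=0$, where $c\ge2$. Let $\omega$ be a cyclic one-cocycle with $\omega(R_a,R_b)=0$ for $a+b>c$. Then $S^{\lfloor(c+1)/3\rfloor}[\omega]=0$, and by Theorem \ref{example} no smaller power of $S$ works in general. This is a sharp form, in degree one, of Goodwillie's nilpotence theorem \cite{Go}.
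\end{rmk}

\end{document}
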